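\documentclass[11pt]{amsart}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amssymb,amsmath,amsfonts}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{maintheorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem*{rem}{Remark}
\newtheorem*{example}{Example}

\newcommand\bC{\mathbb C}
\newcommand\bZ{\mathbb Z}
\newcommand\bI{\mathbb I}
\newcommand\one{\mathbf 1}
\newcommand\fC{\mathfrak C}
\newcommand\fD{\mathfrak D}
\newcommand\fW{\mathfrak W}
\newcommand\cD{\mathcal D}
\newcommand\cM{\mathcal M}
\newcommand\cQ{\mathcal Q}
\newcommand\cR{\mathcal R}
\newcommand\cT{\mathcal T}
\newcommand\cV{\mathcal V}
\newcommand\rH{\mathrm H}
\newcommand\fd{\mathrm{fd}}
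\newcommand\id{\mathrm{id}}
\newcommand\Cl{\mathrm{Cl}}
\newcommand\SVec{\mathbf{SVec}}
\newcommand\Vect{\mathbf{Vec}}
\newcommand\Mod{\mathbf{Mod}}
\newcommand\Cat{\mathbf{Cat}}
\newcommand\PR{\mathbf{Pr}}
\newcommand\Bord{\mathbf{Bord}}
\DeclareMathOperator\Hom{Hom}
\DeclareMathOperator\End{End}
\DeclareMathOperator\Map{Map}
\DeclareMathOperator\pic{pic}
\DeclareMathOperator\br{br}
\DeclareMathOperator\fib{fib}
\DeclareMathOperator\tr{tr}

\title[Fibre Functors in All Dimensions]{Fibre Functors in All Dimensions and the Locality of Topological Field Theories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every $n\geq 2$, we construct a symmetric monoidal $n$-category $\fW_n$ whose surface operators form $2\SVec$, and whose invertible objects are classified by the Pontryagin dual of the sphere spectrum. We prove that every fibre 2-functor on the surface operators of a symmetric monoidal $n$-category with duals extends to a functor into $\fW_n$, uniquely up to equivalence. It follows that Deligne's theorem holds for symmetric fusion $n$-categories, and that every once-extended topological field theory is fully local in a unique way. We then show that an oriented theory in the sense of Atiyah, of any dimension $n\geq 2$, extends to points with values in $\fW_n$ exactly when its algebra of local operators is semisimple.
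\end{abstract}

\maketitle

\section{Introduction}

The topological operators of a quantum field theory form a higher category, which becomes more commutative as the operators are given more room to move. In the fully symmetric case one expects that all of them can be condensed, provided that the vacuum is understood generously enough. For line operators this is Deligne's theorem \cite{De}: once the vacuum contains a fermion, every symmetric fusion category maps to it. For surface operators, D\'ecoppet and Yu proved that nothing more is needed, so that the target is $2\SVec$ \cite{DY}. One dimension higher the pattern breaks. The work of Freed, Scheimbauer and Teleman \cite{FST} produces symmetric fusion 3-categories with no fibre functor to $3\SVec$. A Deligne theorem in all dimensions must therefore begin by finding the right vacuum.

The same problem arises when one asks whether a topological field theory is local. A theory in the sense of Atiyah \cite{At} can be cut along hypersurfaces, whereas a fully local theory can be cut down to points \cite{Lu}. The latter notion depends on a target $n$-category. Hopkins proposed that there is a universal target, whose invertible objects are governed by the Pontryagin dual $\bI$ of the sphere spectrum (see \cite{FH,FST}). One would like to construct this target, and to know which theories extend to it.

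This article answers both questions with one construction. If $\fC$ is a symmetric monoidal $n$-category, we write $\Omega\fC=\End_\fC(\one)$. Thus $\Omega^{n-1}\fC$ is the category of lines of $\fC$, and $\Omega^{n-2}\fC$ is its 2-category of surfaces.

\begin{maintheorem}\label{main:extension}
There are symmetric monoidal $n$-categories with duals $\fW_n$, for $n\geq 1$, with $\fW_1=\SVec$, $\fW_2\simeq 2\SVec$ and $\Omega\fW_{n+1}\simeq\fW_{n}$, which have the following properties.
\begin{enumerate}
\item[a.] If $n\geq 2$ and $\fC$ is any symmetric monoidal $(\infty,n)$-category with duals, then every symmetric monoidal functor $\Omega^{n-2}\fC\to 2\SVec$ extends to a symmetric monoidal functor $\fC\to\fW_n$. The extension is unique up to equivalence.
\item[b.] The Picard spectrum of $\fW_n$ is the connective cover of $\Sigma^n\bI$.
\end{enumerate}
\end{maintheorem}

\noindent By the Yoneda lemma, property a determines $\fW_n$ up to equivalence. Its first consequence extends \cite{De} and \cite{DY} to operators of every dimension.

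\begin{maintheorem}\label{main:deligne}
Every symmetric fusion $n$-category admits a fibre functor to $\fW_n$, unique up to equivalence.
\end{maintheorem}

In Theorem \ref{main:extension}, the source is not assumed to be finite, semisimple, or even linear. We may therefore take it to be a bordism category.

\begin{maintheorem}\label{main:once}
For every $n\geq 2$ and every tangential structure, each once-extended $n$-dimensional topological field theory with values in $2\SVec$ extends to a fully local theory with values in $\fW_n$, uniquely up to equivalence.
\end{maintheorem}

It remains to decide which unextended theories are local. We show, by an induction on handles, that this is detected on a single manifold. Recall that the state space $Z(S^{n-1})$ is a commutative algebra, the algebra of local operators.

\begin{maintheorem}\label{main:atiyah}
Let $Z$ be an oriented topological field theory of dimension $n\geq 2$ in the sense of Atiyah, with values in complex vector spaces. The following are equivalent.
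\begin{enumerate}
\item[a.] The algebra $Z(S^{n-1})$ is semisimple.
\item[b.] The theory $Z$ extends to codimension two with values in $2\SVec$.
\item[c.] The theory $Z$ extends to points with values in $\fW_n$.
\end{enumerate}
When they exist, these extensions are unique up to equivalence.
\end{maintheorem}

\noindent In particular, every such theory with a unique state on the sphere is fully local. So is every unitary theory, and in that case the fully local theory is determined by its partition function (corollary \ref{cor:unitary}).

Let us explain how this relates to earlier work. In lectures since 2021, Johnson-Freyd has announced joint work with Reutter constructing an algebraic closure of $n\Vect$, which receives a functor from every symmetric monoidal $n$-category that is not too large, and whose invertible objects are dual to the stable stems \cite{JFR}. The statements of Theorem \ref{main:extension}b and of the existence part of Theorem \ref{main:deligne} should be credited to them. We know of no written proof. They also announce a description of the higher Galois group, which we do not address. For $n=3$, a target with this Picard spectrum was built in \cite{FST}, where it is used to extend Reshetikhin--Turaev theories to points. Building the target out of graded extensions is an idea that we take from these two sources. We expect their targets to agree with ours, but we do not prove this. For $n=2$, the existence statement in Theorem \ref{main:atiyah} goes back to \cite{SP}. To our knowledge, Theorems \ref{main:extension}a, \ref{main:once} and \ref{main:atiyah} are new in general dimension. Semisimplicity of unextended theories was studied in \cite{Re,RSP}, where it is imposed both on the local operators and on a fusion algebra. In our setting the first condition turns out to suffice.

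The article is organized as follows. In \S\ref{section:preliminary} we fix our conventions on higher categories and recall the results that we use. In \S\ref{section:target} we construct $\fW_n$. In \S\ref{section:condensation} we study condensations, and show that simple objects have grouplike fusion rules up to condensation. Theorems \ref{main:extension}, \ref{main:deligne} and \ref{main:once} are proven in \S\ref{section:fibre}, and Theorem \ref{main:atiyah} in \S\ref{section:TFT}. The cobordism hypothesis is not used.

\section{Preliminaries on Higher Categories}\label{section:preliminary}

\subsection{Duals and Looping}
We work over $\bC$. By an $n$-category we mean an $(\infty,n)$-category. The small ones form an $\infty$-category $\Cat_n$, namely that of categories enriched in $\Cat_{n-1}$, where $\Cat_0$ is the $\infty$-category of spaces. If $\fC$ is symmetric monoidal, we write $\mathrm B\Omega\fC$ for its full subcategory on the unit. Symmetric monoidal functors $\mathrm B\Omega\fC\to\fD$ are the same as symmetric monoidal functors $\Omega\fC\to\Omega\fD$.

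We say that $\fC$ \emph{has duals} if its objects are dualizable and its $k$-morphisms have left and right adjoints for $0<k<n$. We write $X^*$ for duals and $f^R$ for right adjoints. Every symmetric monoidal $n$-category $\fD$ has a maximal subcategory with duals $\fD^\fd$, through which every symmetric monoidal functor from an $n$-category with duals factors uniquely \cite[\S2.3]{Lu}. It is obtained by discarding the morphisms without adjoints, starting in the top dimension, and finally the objects without duals. In particular $\Omega(\fD^\fd)=(\Omega\fD)^\fd$.

\begin{lemma}\label{lem:folding}
Suppose that $\fC$ has duals, and let $a,b$ be parallel $(k-1)$-morphisms, with $1\leq k\leq n$. Then $\Hom(a,b)\simeq\Hom_{\Omega^{k-1}\fC}(\one,c)$ for some object $c$ of $\Omega^{k-1}\fC$.
\end{lemma}
\begin{proof}
For $k=1$, take $c=b\otimes a^*$. For $k>1$, we may assume by induction that $a$ and $b$ are 1-morphisms of $\Omega^{k-2}\fC$ with source $\one$. Then take $c=a^Rb$.
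\end{proof}

A morphism $t$ of an ordinary category is called \emph{regular} if $tst=t$ for some morphism $s$. Every morphism of a semisimple category is regular, and a retract of a regular morphism is regular.

\subsection{Compactly Generated Modules}
We handle completions of higher categories through iterated module categories, following \cite{St,Ao,Sc}. Let $\PR$ be the $\infty$-category of compactly generated $\infty$-categories, and of functors preserving colimits and compact objects. Its colimits and its tensor product are those of presentable $\infty$-categories. For a commutative algebra $\cV$ in $\PR$, we write $\Mod(\cV)$ for the $\infty$-category of $\cV$-modules in $\PR$. A set of objects \emph{generates} a module if it does so under colimits and the action of $\cV$. We write $\langle X\rangle$ for the full submodule generated by $X$. We use the following facts.

\begin{enumerate}
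\item[(P1)] $\Mod(\cV)$ is again a commutative algebra in $\PR$. Both $\cV\mapsto\Mod(\cV)$ and the passage to compact objects commute with filtered colimits \cite[\S2.1]{Ao}.
\item[(P2)] A $\cV$-module is enriched in $\cV$, with $\hom(X,-)$ right adjoint to $-\otimes X$. The functor sending a module to its enriched category of compact objects has a left adjoint, given by enriched presheaves \cite{Hi,He}. This left adjoint is symmetric monoidal \cite{RZ}.
\item[(P3)] An object $X$ is called \emph{atomic} if $\hom(X,-)$ preserves colimits and the action of $\cV$. The Yoneda embedding is fully faithful, and the representable presheaves are atomic generators. Conversely, a module generated by a set of atomic objects is the module of presheaves on the enriched category that they span \cite{RZ}.
\end{enumerate}

\subsection{Brauer Spectra and Graded Extensions}
We write $\pic(\cV)$ for the connective spectrum of invertible objects of $\cV$, and $\br(\cV)=\pic(\Mod(\cV))$. Then $\pic(\cV)$ is the connective cover of $\Sigma^{-1}\br(\cV)$. Invertible objects are compact, so both spectra commute with filtered colimits by (P1).

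Let $E$ be an abelian group and $\varphi:\rH E\to\br(\cV)$ a map of spectra. The colimit
$$\cV[\varphi]=\bigoplus_{x\in E}\varphi(x)$$
is an $E$-graded commutative $\cV$-algebra, the Thom algebra of $\varphi$. It has the following universal property \cite[\S3]{ACB}, which holds over any presentably symmetric monoidal base \cite[\S7]{CCRY}.

\begin{enumerate}
\item[(P4)] For a commutative $\cV$-algebra $\cD$, the space of $\cV$-algebra maps $\cV[\varphi]\to\cD$ is the space of nullhomotopies of the composite $\rH E\to\br(\cV)\to\br(\cD)$.
\end{enumerate}

The spectrum $\bI$ is characterized by $[Y,\Sigma^m\bI]=\Hom(\pi_mY,\bC^\times)$. Thus an isomorphism $\pi_mY\cong\bC^\times$ determines a map $\chi:Y\to\Sigma^m\bI$ up to homotopy.

\begin{definition}
A connective spectrum $Y$ with $\pi_mY\cong\bC^\times$ is \emph{$m$-faithful} if $\chi$ is injective on $\pi_0$ and bijective on $\pi_i$ for $i>0$. It is \emph{$m$-complete} if $\chi$ is also surjective on $\pi_0$.
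\end{definition}

\noindent Physically, $\chi$ sends an invertible phase to its partition function on framed manifolds. Faithfulness says that phases are told apart by their partition functions, and completeness says that all partition functions occur.

\section{Construction of the Target}\label{section:target}

\subsection{Super 2-Vector Spaces}
Let $\cV_1=\cR_1$ be the ordinary category of all super vector spaces, and let $\cV_2=\Mod(\cR_1)$. The objects of $\cV_2$ are ordinary additive categories, and natural transformations make $\cV_2$ into a 2-category. By ind-completion, we view the 2-category $2\SVec$ of finite semisimple $\SVec$-module categories as a full subcategory of $\cV_2$. It has duals. It has two simple objects, namely $\SVec$ and the category of modules over the Clifford algebra $\Cl_1$, and these are its invertible objects. The next lemma is a variant of \cite[Appendix A]{BDSV}.

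\begin{lemma}\label{lem:2dualizable}
If $\cM$ is dualizable in $\cV_2$, and its coevaluation has a right adjoint in $\cV_2$, then $\cM$ belongs to $2\SVec$. Moreover, $\pic(\cV_2)$ is $2$-complete.
\end{lemma}
\begin{proof}
The coevaluation is an object $c$ of $\cM\otimes\cM^*$ such that $\Hom(c,-)$ preserves direct sums and cokernels. The category $\cM\otimes\cM^*$ is generated under colimits by the objects $m\boxtimes f$ with $m$ and $f$ compact. Hence $c$ is a retract of a finite sum $\bigoplus_i m_i\boxtimes f_i$. By the zigzag identity, $\id_\cM$ is a retract of $a\mapsto\bigoplus_i f_i(a)\otimes m_i$, where $f_i(a)$ is a super vector space, which is finite dimensional if $a$ is compact. It follows that the functor $\bigoplus_if_i$ is faithful, and that every morphism of $\cM$ is regular. So the endomorphism algebra of a compact object is finite dimensional and semisimple, and the compact objects form a semisimple category. Up to parity shift, every simple object is a summand of some $m_i$. This proves the first claim.

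The first claim applies to invertible objects, so the homotopy groups of $\pic(\cV_2)$ are $\bZ_2$, $\bZ_2$ and $\bC^\times$. The Hopf element $\eta$ acts by taking dimensions. The dimension of $\Cl_1$ is the odd line, whose dimension is $-1$. Since the first two stable stems are generated by $\eta$ and $\eta^2$, the second claim follows.
\end{proof}

\subsection{Trivializing Brauer Classes}
The following construction adjoins a trivialization for each anomaly whose partition function is trivial.

\begin{proposition}\label{prop:closure}
Let $\cV$ be a semiadditive commutative algebra in $\PR$ with indecomposable unit, and suppose that $\pic(\cV)$ is $m$-faithful, with $m\geq 1$. There is a sequence of Thom algebras $\cV=\cV^{(0)}\subseteq\cV^{(1)}\subseteq\cdots$, with fully faithful inclusions, whose colimit $\cR$ is such that $\pic(\cR)$ is $m$-complete and $\br(\cR)$ is $(m+1)$-faithful.
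\end{proposition}
\begin{proof}
Let $G$ be the fibre of $\chi:\br(\cV)\to\Sigma^{m+1}\bI$. By hypothesis $\pi_iG=0$ for $i>0$, so the connective cover of $G$ is $\rH E$ with $E=\pi_0G$. Let $\varphi$ be the composite $\rH E\to G\to\br(\cV)$, and put $\cV^{(1)}=\cV[\varphi]$. It contains $\cV$ as the full subcategory of objects of degree zero. By (P4), the kernel of $\chi$ on $\pi_0\br(\cV)$ dies in $\br(\cV^{(1)})$.

We claim that $\pic(\cV^{(1)})$ is $m$-complete. First, an invertible object $X=\bigoplus X_x$ is homogeneous. Indeed, let $Y=\bigoplus Y_x$ be its inverse. As the unit is indecomposable, $X_x\otimes Y_{-x}\simeq\one$ for some $x$. For $x'\neq x$ we have $X_{x'}\otimes Y_{-x}=0$, so that $X_{x'}=0$. Next, an invertible object of degree $x$ is the same as an equivalence of modules $\cV\simeq\varphi(x)$. Therefore the map $\tau_{\geq0}\fib(\varphi)\to\pic(\cV^{(1)})$, induced by the canonical nullhomotopy in (P4), is bijective on $\pi_0$. It is bijective on the higher homotopy groups, because on both sides these are the ones of $\pic(\cV)$. Finally, there is a map
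$$\fib(\varphi)\to\fib\big(G\to\br(\cV)\big)\simeq\Sigma^m\bI.$$
Its fibre is that of $\rH E\to G$, which is concentrated in degrees at most $-2$. This proves the claim.

We can now iterate. Every $\pic(\cV^{(i)})$ with $i\geq1$ is $m$-complete, so $\pic(\cR)$ is as well. A class of $\pi_0\br(\cR)$ in the kernel of $\chi$ comes from such a class over some $\cV^{(i)}$, and so it vanishes over $\cV^{(i+1)}$.
\end{proof}

For $n\geq2$, we define inductively $\cV_n=\Mod(\cR_{n-1})$, and we let $\cR_n\supseteq\cV_n$ be given by proposition \ref{prop:closure} with $m=n$. Let us check the hypotheses. The category $\cV_n$ is semiadditive because $\PR$ is. A decomposition of its unit $\cR_{n-1}$ would decompose the unit of $\cR_{n-1}$. Lastly, $\pic(\cV_n)=\br(\cR_{n-1})$ is $n$-faithful, by lemma \ref{lem:2dualizable} if $n=2$ and by induction otherwise. We record that
\begin{equation}\label{eq:tower}
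\pic(\cR_n)\text{ is $n$-complete}\qquad\text{and}\qquad\br(\cR_n)\text{ is $(n+1)$-faithful}.
\end{equation}

\subsection{Underlying Higher Categories}\label{sub:underlying}
We define symmetric monoidal left adjoints $L_n:\Cat_n\to\cV_{n+1}$, with lax symmetric monoidal right adjoints $U_n$. The functor $L_0$ is the unit of $\cV_1$. For $n\geq 1$, the $\cR_n$-module $L_n\fC$ consists of the presheaves on the $\cR_n$-enriched category with the same objects as $\fC$, and with hom objects
$$L_{n-1}\Hom_\fC(X,Y)\in\cV_n\subseteq\cR_n.$$
This is a symmetric monoidal left adjoint by (P2).

The right adjoint is described as follows. For objects $X,Y$ of an $\cR_n$-module $\cM$, let $H(X,Y)\in\cV_n$ be the image of $\hom(X,Y)$ under the right adjoint of $\cV_n\subseteq\cR_n$. If $n\geq2$, this is an $\cR_{n-1}$-module, whose compact objects are the morphisms $X\to Y$. Composition is $\cR_{n-1}$-linear and preserves colimits in each variable. We regard $\cM$ as an $n$-category by setting $\Hom(X,Y)=U_{n-1}H(X,Y)$, and $U_n\cM$ is its full subcategory on the compact objects. The $n$-morphisms between two given $(n-1)$-morphisms form a vector space.

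If $\cD$ is a commutative $\cR_n$-algebra, then $U_n\cD$ is symmetric monoidal. If moreover $n\geq 2$ and $\cR_n\to\cD$ is fully faithful, then $H(\one,\one)$ is the unit algebra $\cR_{n-1}$ of $\cV_n$, whence
\begin{equation}\label{eq:loop}
\Omega U_n\cD\simeq U_{n-1}\cR_{n-1}.
\end{equation}

\begin{definition}
We set $\fW_n=(U_n\cR_n)^\fd$.
\end{definition}

\noindent We have $\fW_1=\SVec$, and $\Omega\fW_{n+1}\simeq\fW_{n}$ by \eqref{eq:loop}. Invertible objects belong to $\fW_n$, so Theorem \ref{main:extension}b follows from \eqref{eq:tower}.

\section{Condensations and Simple Objects}\label{section:condensation}

\subsection{Local Operators}
Let $\cM$ be an $\cR_n$-module. It is semiadditive. If $n\geq 2$, the zero morphism $X\to Y$ is the zero object of $H(X,Y)$. The ring of \emph{local operators} of an object $X$ is defined by $O(X)=\End(X)$ if $n=1$, and by $O(X)=O(\id_X)$ if $n\geq2$, where $\id_X$ is viewed in $H(X,X)$. By induction, $O(X)=0$ if and only if $X=0$. For $n\geq2$, the ring $O(X)$ is commutative, and $O(X_1\oplus X_2)=O(X_1)\times O(X_2)$.

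\begin{lemma}\label{lem:splitting}
If $O(X)$ contains an idempotent other than $0$ and $1$, then $X$ is a direct sum of two nonzero objects.
\end{lemma}
\begin{proof}
For $n=1$, this holds because idempotents split. For $n\geq2$, induction gives $\id_X\simeq p\oplus q$ with $p,q\neq0$. An endomorphism of $\id_X$ acts in the same way on the two factors of $\id_X\circ\id_X$. Applying this to the projector onto $p$ shows that $pq=qp=0$. So for every $Y$, the assignment $a\mapsto(pa,qa)$ is an equivalence
$$\Map(Y,X)\simeq\{a: qa=0\}\times\{a:pa=0\},$$
and it is natural in $Y$. Each factor is a retract of a representable functor, so it is representable. The representing objects are nonzero since $p$ and $q$ are.
\end{proof}

The inclusion and the projection of a direct summand are adjoint to each other on both sides. The units and counits are either invertible, or are themselves inclusions and projections of direct summands. Hence these morphisms have adjoints at all levels. Further, a direct summand of a dualizable object is dual to the corresponding summand of the dual. It follows that, for a commutative $\cR_n$-algebra $\cD$, the $n$-category $(U_n\cD)^\fd$ contains the direct summands of its objects, together with their inclusions and projections.

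\subsection{Condensations}
We use the special case of the notion of \cite{GJF} in which the sections are adjoints.

\begin{definition}
A morphism of an $\cR_1$-module is a \emph{condensation} if it has a section. For $n\geq2$, a morphism $f:X\to Y$ of an $\cR_n$-module is a \emph{condensation} if it has a right adjoint $g$, and the counit $fg\to\id_Y$ is a condensation in $H(Y,Y)$.
\end{definition}

\begin{lemma}\label{lem:condensation}
If $f:X\to Y$ is a condensation, then $Y$ belongs to $\langle X\rangle$.
\end{lemma}
\begin{proof}
This is clear for $n=1$, so let $n\geq2$. The inclusion of $\langle X\rangle$ has a right adjoint. Let $u:T\to Y$ be the counit at $Y$, so that $u_*:H(X,T)\to H(X,Y)$ is an equivalence. It suffices to show that $u$ has a section.

Let $K_T\subseteq H(Y,T)$ be the closure under finite colimits and retracts of the objects $bg$, where $b:X\to T$. Define $K_Y\subseteq H(Y,Y)$ in the same way. For any $a:Y\to T$, the adjunction $f\dashv g$ gives
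$$\Map(bg,a)\simeq\Map(b,af)\simeq\Map(ub,uaf)\simeq\Map(ubg,ua).$$
Taking finite colimits and retracts in the first variable, we find that $u_*:K_T\to K_Y$ is fully faithful. It preserves finite colimits, its source is idempotent complete, and its image contains the generators. So it is an equivalence.

By induction $\id_Y\in\langle fg\rangle$. This submodule is generated under colimits by the objects $v\otimes fg\simeq(v\otimes f)g$ of $K_Y$, where $v$ is compact in $\cR_{n-1}$. As $\id_Y$ is compact, it belongs to $K_Y$. Thus $\id_Y\simeq us$ for some $s:Y\to T$.
\end{proof}

\subsection{Grouplike Fusion Rules}
Let $n\geq2$, and let $\cD$ be a commutative $\cR_n$-algebra such that $\cR_n\to\cD$ is fully faithful. By \eqref{eq:loop}, the category of lines of $(U_n\cD)^\fd$ is $\SVec$.

\begin{definition}
A full subcategory $\fD$ of $(U_n\cD)^\fd$ is \emph{semisimple} if it contains $\one$, is closed under tensor products, duals and direct summands, and if all of its $n$-morphisms are regular. An object $X$ is \emph{simple} if $O(X)$ is a field.
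\end{definition}

The next result is a higher dimensional form of the argument of Johnson-Freyd and Yu that fusion 2-categories without lines are grouplike \cite{JFY}. Part c generalizes the categorical Schur lemma of \cite{DR}.

\begin{proposition}\label{prop:simple}
Let $\fD$ be semisimple.
\begin{enumerate}
\item[a.] Every object of $\fD$ is a finite direct sum of simple objects.
\item[b.] Duals and tensor products of simple objects of $\fD$ are simple.
\item[c.] If $f:X\to Y$ is a nonzero 1-morphism of $\fD$ between simple objects, then $\langle X\rangle=\langle Y\rangle$.
\end{enumerate}
\end{proposition}
\begin{proof}
For $X$ in $\fD$, we define 1-morphisms $u_k:\one\to o_k$ of $\Omega^k\fD$. Let $o_0=X\otimes X^*$, with $u_0$ the coevaluation. Let $o_{k+1}=u_k^Ru_k$, with $u_{k+1}$ the unit. The equivalences $\End(X)\simeq\Hom(\one,o_0)$ and $\End(u_k)\simeq\Hom(\one,o_{k+1})$ send the identities to $u_0$ and $u_{k+1}$. Put $u=u_{n-2}$ and $S(X)=u^Ru$. This is a finite dimensional superalgebra, and there are ring isomorphisms $O(X)\cong\End(u)\cong S(X)_0$. Duals and adjoints are compatible with tensor products, so
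\begin{equation}\label{eq:multiplicative}
S(X\otimes Y)\cong S(X)\otimes S(Y)
\end{equation}
as superalgebras.

The algebra $S(X)_0$ is commutative and all of its elements are regular, so it is a finite product of copies of $\bC$. Part a follows from lemma \ref{lem:splitting}, by induction on the number of factors. We also see that the simple objects are the nonzero indecomposable ones, so they are closed under duals.

Let $X$ be simple, so that $S(X)_0=\bC$. An odd element of $S(X)$ is a morphism $t:u\circ\Pi\to u$, where $\Pi$ is the odd line. Suppose that $t\neq0$, and write $tst=t$. Then $ts$ and $st$ are nonzero idempotents in fields, so $t$ is invertible and $S(X)\cong\Cl_1$. By \eqref{eq:multiplicative}, we get $O(X^{\otimes3})\cong(\Cl_3)_0\cong M_2(\bC)$, which is not commutative. This contradiction shows that $S(X)=\bC$. Part b now follows from \eqref{eq:multiplicative}.

For part c, put $\epsilon_0=f$, and let $\epsilon_{k+1}:\epsilon_k\epsilon_k^R\to\id$ be the counit. By the triangle identity, $\epsilon_{k+1}=0$ would imply $\epsilon_k=0$. So the $n$-morphism $t=\epsilon_{n-1}$ is nonzero. If $tst=t$, then $ts$ is a nonzero idempotent of $O(Y)$, so that $ts=1$. Hence $f$ is a condensation, and $Y\in\langle X\rangle$ by lemma \ref{lem:condensation}. The same argument applies to $f^R$, which is nonzero.
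\end{proof}

\noindent Applying part c to the coevaluation, we see that $X\otimes X^*$ is a condensation defect whenever $X$ is simple. Physically, once the lines are trivial, every simple operator is invertible up to condensation.

\begin{proposition}\label{prop:W2}
The inclusion $2\SVec\subseteq\fW_2$ is an equivalence.
\end{proposition}
\begin{proof}
Write $\cR_2$ as the colimit of the algebras $\cV^{(i)}$ of proposition \ref{prop:closure}, and let $\fD^{(i)}$ be the full subcategory of $\fW_2$ on the objects lying in $\cV^{(i)}$. By (P1), these exhaust $\fW_2$. In a graded algebra, the dual of an object of degree $x$ has degree $-x$. So each $\fD^{(i)}$ is closed under duals, and lemma \ref{lem:2dualizable} gives $\fD^{(0)}=2\SVec$.

Suppose that $\fD^{(i)}=2\SVec$. Every object of $\fD^{(i+1)}$ is a finite sum of homogeneous ones. For homogeneous $X$ and $Y$, the category $\Hom(X,Y)\simeq\Hom(\one,Y\otimes X^*)$ vanishes unless the degrees agree, and in that case $Y\otimes X^*$ belongs to $2\SVec$. Thus $\fD^{(i+1)}$ is semisimple. A simple object $X$ is homogeneous, so $X\otimes X^*$ is a simple object of $2\SVec$ by proposition \ref{prop:simple}b. It is therefore invertible, and so is $X$. Both $\pic(\cV_2)$ and $\pic(\cR_2)$ are $2$-complete, so they agree, and $X$ belongs to $2\SVec$. By proposition \ref{prop:simple}a, we conclude that $\fD^{(i+1)}=2\SVec$.
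\end{proof}

\section{Fibre Functors}\label{section:fibre}

\subsection{Extending by One Dimension}

\begin{theorem}\label{thm:step}
Let $\fC$ be a symmetric monoidal $n$-category with duals, with $n\geq2$, and let $F:\Omega\fC\to\fW_{n-1}$ be a symmetric monoidal functor. If $n=2$, assume the following.
\begin{enumerate}
\item[$(*)$] For every object $X$ and all $a_1,\dots,a_r:\one\to X$, the superalgebra $\bigoplus_{k,l}F(a_k^Ra_l)$ is semisimple.
\end{enumerate}
Then the space of symmetric monoidal extensions $\fC\to\fW_n$ of $F$ is an Eilenberg--MacLane space $K(\Hom(E,\bC^\times),n)$, for some abelian group $E$. In particular, it is nonempty and connected.
\end{theorem}

\begin{proof}
We condense $\Omega\fC$ along $F$, and show that the result is a Thom algebra.

\emph{Step 1: Base change.} Write $\cR=\cR_n$ and $\cQ=L_n(\mathrm B\Omega\fC)$. By \eqref{eq:loop} and adjunction, $F$ is a map of commutative $\cR$-algebras $F_!:\cQ\to\cR$. Put
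$$\cD=L_n\fC\otimes_\cQ\cR.$$
The space of extensions of $F$ is the space of $\cR$-algebra maps $\cD\to\cR$. There is a canonical symmetric monoidal functor $j:\fC\to(U_n\cD)^\fd$, and the objects $j(X)$ generate $\cD$ as an $\cR$-module.

By (P3), the functor $\cQ\to L_n\fC$ is fully faithful. Its right adjoint $\rho$ is restriction of presheaves, which preserves colimits and the action of $\cR$. As $\cQ$ is generated by its unit, $\rho$ is even $\cQ$-linear. So this adjunction, and the invertibility of its unit, are preserved by base change along $F_!$. We conclude that $\cR\to\cD$ is fully faithful, that its right adjoint $\Gamma=\hom(\one,-)$ preserves colimits and the action of $\cR$, and that $\Gamma(j(X))\simeq F_!\rho(X)$. In particular, every dualizable object $Y$ of $\cD$ is atomic, since $\hom(Y,-)\simeq\Gamma(-\otimes Y^*)$.

\emph{Step 2: Morphisms out of the unit.} Put $A=L_{n-1}\Omega\fC$ and $N=L_{n-1}\Hom_\fC(\one,X)$. Then $\cQ$ is the category of $A$-modules in $\cR$, and $\rho(X)$ is the module $N$. Applying $F_!$ to its bar resolution gives
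$$\Gamma(j(X))\simeq\big|\,N\otimes A^{\otimes\bullet}\,\big|.$$
The map from the object of $0$-simplices $N$ is the one induced by $j$. All the terms lie in $\cV_n=\Mod(\cR_{n-1})$, which is closed under colimits in $\cR$. Hence $\Gamma(j(X))$ lies in $\cV_n$, and it coincides with $H(\one,j(X))$. A geometric realization of modules is generated by the image of its $0$-simplices. So $H(\one,j(X))$ is generated by the objects $j(a)$, for $a:\one\to X$ in $\fC$. More generally, if $r:j(X)\to Y$ is the projection onto a direct summand, then
\begin{equation}\label{eq:generation}
\Gamma(Y)=H(\one,Y)\text{ is generated by the objects }r\circ j(a).
\end{equation}

\emph{Step 3: Semisimplicity.} Let $\fD$ be the full subcategory of $(U_n\cD)^\fd$ on the direct summands of the objects $j(X)$. We claim that it is semisimple. Only the regularity of the $n$-morphisms needs proof.

If $n\geq3$, then $\Omega^{n-2}\fD\simeq2\SVec$ by \eqref{eq:loop} and proposition \ref{prop:W2}. By lemma \ref{lem:folding} with $k=n-1$, every $n$-morphism of $\fD$ is a morphism in a semisimple category.

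If $n=2$, then $j(a)$ is an atomic object of $H(\one,j(X))$, because $\hom(j(a),-)$ is composition with $j(a^R)$. In particular $\hom(j(a),j(b))=F(a^Rb)$. By \eqref{eq:generation}, (P3) and $(*)$, the category $H(\one,j(X))$ is semisimple. Every $H(Y,Y')\simeq H(\one,Y'\otimes Y^*)$ with $Y,Y'$ in $\fD$ is a direct factor of such a category. This proves the claim.

\emph{Step 4: The grading.} By proposition \ref{prop:simple}a, the simple objects of $\fD$ generate $\cD$, and they are atomic by step 1. Let $X,Y$ be simple, and suppose that $\hom(X,Y)=\Gamma(Y\otimes X^*)$ is nonzero. By \eqref{eq:generation}, there is a nonzero 1-morphism $\one\to Y\otimes X^*$ in $\fD$, and therefore a nonzero 1-morphism $X\to Y$ in $\fD$. By proposition \ref{prop:simple}c, $\langle X\rangle=\langle Y\rangle$. Let $\{\cD_x\}_{x\in E}$ be the distinct submodules of the form $\langle X\rangle$ with $X$ simple. It follows from (P3) that
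$$\cD\simeq\bigoplus_{x\in E}\cD_x.$$

If $X$ is simple, then $\langle X\otimes X^*\rangle=\langle\one\rangle=\cR$, by parts b and c of proposition \ref{prop:simple}. So for simple $X$ and $Y$, the objects $X\otimes X^*$ and $Y\otimes Y^*$ lie in $\cR$, and the canonical map
$$\hom(X,X)\otimes\hom(Y,Y)\to\hom(X\otimes Y,X\otimes Y)$$
is an equivalence. By (P2) and (P3), multiplication is then an equivalence $\langle X\rangle\otimes_\cR\langle Y\rangle\simeq\langle X\otimes Y\rangle$. Thus $E$ is an abelian group, each $\cD_x$ is an invertible $\cR$-module, and $\cD_x\otimes_\cR\cD_y\simeq\cD_{x+y}$. Summing over $y$, the inclusion of $\cD_x$ induces an equivalence $\cD_x\otimes_\cR\cD\simeq\cD$.

\emph{Step 5: The obstruction vanishes.} Let $G$ be the connective cover of the fibre of $\br(\cR)\to\br(\cD)$. Since $\cR\to\cD$ is fully faithful, $G$ is discrete. Its points are the invertible $\cR$-modules equipped with a trivialization over $\cD$. By step 4, $x\mapsto\cD_x$ is a homomorphism $E\to\pi_0G$. It gives a map of spectra $\varphi:\rH E\to\br(\cR)$ together with a nullhomotopy over $\cD$. By (P4) we obtain an algebra map $\cR[\varphi]\to\cD$. On the summand $\varphi(x)=\cD_x$ it is the inclusion, so it is an equivalence.

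By (P4) again, the algebra maps $\cD\to\cR$ are the nullhomotopies of $\varphi$. According to \eqref{eq:tower}, the nonempty space $\Map(\rH E,\br(\cR))$ is a union of components of
$$\Map(\rH E,\Sigma^{n+1}\bI)\simeq K(\Hom(E,\bC^\times),n+1).$$
The latter is connected, so the two spaces agree. The space of paths from $\varphi$ to $0$ is therefore $K(\Hom(E,\bC^\times),n)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main:extension}]
Part b and the equivalences $\Omega\fW_{n+1}\simeq\fW_{n}$ were obtained in \S\ref{sub:underlying}, and $\fW_2$ was identified in proposition \ref{prop:W2}. For part a, apply theorem \ref{thm:step} to the $k$-category $\Omega^{n-k}\fC$ for $k=3,\dots,n$ in turn. This shows that the space of extensions is nonempty and 2-connected.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main:once}]
For any tangential structure, the bordism $n$-category $\Bord_n$ has duals, and $\Omega^{n-2}\Bord_n$ is the bordism 2-category of closed $(n-2)$-manifolds \cite{Lu,CS}. Apply Theorem \ref{main:extension}a.
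\end{proof}

\subsection{Symmetric Fusion Higher Categories}
We refer to \cite{DR,JF} for fusion $n$-categories. The only properties of a symmetric fusion $n$-category $\fC$ that we use are that it is $\bC$-linear, that it has duals, and that $\Omega^{n-2}\fC$ is a symmetric fusion 2-category. A \emph{fibre functor} is a symmetric monoidal functor that is $\bC$-linear on $n$-morphisms. By the folding argument of lemma \ref{lem:folding}, linearity can be checked on $\Omega^{n-1}\fC$.

\begin{lemma}\label{lem:separable}
Let $a$ be a 1-morphism with a right adjoint in a locally semisimple 2-category. Then the algebra $a^Ra$ is separable.
\end{lemma}
\begin{proof}
Let $\epsilon$ be the counit, and choose $s$ with $\epsilon s\epsilon=\epsilon$. The multiplication $\mu=a^R\epsilon a$ and the bimodule map $\sigma=a^Rsa$ satisfy $\mu\sigma\mu=\mu$. As $\mu$ has a right inverse, given by the unit, we get $\mu\sigma=\id$.
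\end{proof}

\begin{proof}[Proof of Theorem \ref{main:deligne}]
By Deligne's theorem \cite{De}, \cite[\S9.9]{EGNO}, the symmetric fusion category $\Omega^{n-1}\fC$ has a fibre functor $F$ to $\SVec$, unique up to isomorphism. Given 1-morphisms $a_1,\dots,a_r:\one\to X$ of $\Omega^{n-2}\fC$, put $a=\bigoplus a_k$. By lemma \ref{lem:separable}, the superalgebra $F(a^Ra)$ is separable, hence semisimple. So $(*)$ holds. By theorem \ref{thm:step}, $F$ extends to $\Omega^{n-2}\fC$, uniquely up to equivalence. We conclude by Theorem \ref{main:extension}a.
\end{proof}

\begin{example}
For $n=2$, we recover the theorem of \cite{DY}. For $n=3$, the invertible objects of $\fW_3$ form a cyclic group of order $24$, whereas $3\SVec$ has no nontrivial invertible objects (see \cite[\S5]{DY}). In \cite{FST}, the corresponding invertible objects generate a sum of $24$ copies of $3\SVec$. This 3-category has no fibre functor to $3\SVec$, because a fibre functor preserves partition functions.
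\end{example}

\section{Locality of Topological Field Theories}\label{section:TFT}

In this section, manifolds are smooth, compact and oriented, and corners are smoothed when necessary. We fix $n\geq2$ and a symmetric monoidal functor $Z:\Omega^{n-1}\Bord_n\to\Vect$. Our task is to verify condition $(*)$ for $\Omega^{n-2}\Bord_n$.

\subsection{Algebras of Operators}
Let $M$ be an $(n-1)$-manifold, viewed as a 1-morphism $\emptyset\to\partial M$. The composite $M^RM$ is the double $DM=\partial(M\times I)$, so that $B(M)=Z(DM)$ is an algebra. An element of $B(M)$ can be \emph{inserted} at any copy of $M\times I$ in an $n$-dimensional bordism: one removes the interior of this copy, and feeds the element into the new boundary. Inserting the unit has no effect, and inserting two elements in adjacent copies amounts to inserting their product. This has the following standard consequences.
\begin{itemize}
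\item An embedding of $M$ in a closed $(n-1)$-manifold $\Sigma$ gives an action of $B(M)$ on $Z(\Sigma)$. Disjoint embeddings give commuting actions.
\item An embedding $M\subseteq M'$ gives a unital algebra map $B(M)\to B(M')$.
\item The algebra $B(M)$ is symmetric Frobenius. Its trace $\tr(x)$ is the value of $Z$ on $\partial(M\times D^2)$, with $x$ inserted at $M\times(\text{arc})$. Here $M$ is shrunk slightly, so that the insertion avoids $\partial M\times D^2$.
\end{itemize}

For an $(n-2)$-manifold $P$, we put $A(P)=B(P\times I)$. Its elements are inserted at copies of $P\times D^2$, and it is commutative. For instance, $A(D^{n-2})=Z(S^{n-1})$ is the algebra of local operators. A reflection of $D^2$ identifies $A(\overline P)$ with $A(P)$, where the bar reverses the orientation.

\begin{definition}
An $(n-2)$-manifold $P$ is \emph{good} if $A(P)$ is semisimple.
\end{definition}

Good manifolds are closed under disjoint union and orientation reversal. We will use two elementary facts. The trace of a semisimple symmetric Frobenius algebra vanishes on nilpotent elements. Conversely, a commutative Frobenius algebra whose trace vanishes on nilpotent elements is semisimple, since its nilradical is then an ideal in the kernel of the trace.

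The argument for the next lemma is due to Moore and Segal \cite{MS}.

\begin{lemma}\label{lem:cardy}
Let $N$ be a good closed $(n-2)$-manifold, and let $M_1,\dots,M_r$ be manifolds with boundary $N$. Then $B=\bigoplus_{k,l}Z(M_k^RM_l)$ is semisimple.
\end{lemma}
\begin{proof}
Reducing $Z$ on $N$ gives a two-dimensional open-closed theory, with closed sector $A(N)$ and boundary conditions $M_k$. Thus $B$ is a symmetric Frobenius algebra, and there is a unital algebra map $\iota$ from $A(N)$ to the center of $B$. Its transpose $\iota^*$ is $A(N)$-linear, and satisfies the Cardy relation $\iota\iota^*(b)=\sum_ib_ibb^i$, where $b_i$ and $b^i$ are dual bases.

Let $e$ be a primitive idempotent of $A(N)$ with $\iota(e)\neq0$. Then $\iota^*$ maps $\iota(e)B$ onto $\bC e$. Summing over such $e$, we find $b$ with $\iota\iota^*(b)=1$. Then $\sum_ib_ib\otimes b^i$ is a separability idempotent for $B$.
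\end{proof}

\subsection{Doubles and Fusion Algebras}
Until the end of \S\ref{sub:handles}, we assume that $n\geq3$.

\begin{lemma}\label{lem:double}
If $P$ is good, then so is its double $N=DP$.
\end{lemma}
\begin{proof}
We have $B(S^1\times P)=Z(S^1\times N)$. Consider the algebra $\mathcal B=B(S^1\times P)\otimes B(S^1\times\overline P)$. View $N\times I$ as a bordism $\emptyset\to N\sqcup\overline N$. For $a\in A(N)$, let $v_a\in\mathcal B$ be the value of $Z$ on $S^1\times N\times I$, with $a$ inserted at the product of $N$ with a disc in $S^1\times I$. We study the elements $v_a$ in two representations of $\mathcal B$.

The first is the regular representation. The multiplication of $\mathcal B$ is given by the product of $S^1$ with a bordism. So the trace of multiplication by $v_{a_1}\cdots v_{a_m}$ is the value of $Z$ on a manifold $S^1\times\Sigma$, where $\Sigma$ is closed and contains $m$ disjoint copies of $N\times I$, along which the $a_i$ are inserted. This value is also the trace on $Z(\Sigma)$ of the product of the commuting operators $a_i$. It vanishes if one of the $a_i$ is nilpotent. Hence, if $a$ is nilpotent and $b$ is arbitrary, all the positive powers of $v_av_b$ have trace zero in the regular representation. Therefore
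\begin{equation}\label{eq:nilpotent}
v_av_b\text{ is nilpotent whenever }a\text{ is nilpotent}.
\end{equation}

The second representation is $A(P)\otimes A(\overline P)$. Here $B(S^1\times P)$ acts on $A(P)$ through the embedding $S^1\times P\subseteq\partial(D^2\times P)$, and similarly for $\overline P$. Let $e,f$ be primitive idempotents of $A(P)$. For $x\in B(S^1\times P)$, the number $\tr(e\cdot x(f))$ is the value of $Z$ on
$$\partial(D^3\times P)=S^2\times P\,\cup\, D^3\times\partial P,$$
with $e$ and $f$ inserted at the poles of $S^2$, and $x$ along an equatorial band. The complement of the product of the band with $P$ is $D^2\times N$, and $e,f$ are inserted in it along the two copies of $P$ in $N$. These two copies give algebra maps $A(P)\to A(N)$. Let $w_{e,f}\in A(N)$ be the product of the images of $e$ and $f$. The $w_{e,f}$ are orthogonal idempotents with sum $1$, and the functional $x\mapsto\tr(e\cdot x(f))$ is $D^2\times N$ with $w_{e,f}$ inserted. It vanishes exactly when $w_{e,f}=0$. A rotation of $D^3$ exchanging the poles then shows that $w_{e,f}\neq0$ implies $w_{f,e}\neq0$.

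Capping both ends of $S^1\times N\times I$ in this way gives $S^2\times N$. So the coefficient of $e\otimes e'$ in $v_a(f\otimes f')$ is
$$\frac{\tr(a\,w_{e,f}\,w_{e',f'})}{\tr(e)\tr(e')}.$$
Now let $a\in w_{e,f}A(N)$ be nilpotent and nonzero. Since $w_{f,e}\neq0$, there is $b\in w_{f,e}A(N)$ with $\tr(b)\neq0$. The formula gives
$$v_av_b(e\otimes e)=\frac{\tr(a)\tr(b)}{\tr(e)^2\tr(f)^2}\;e\otimes e,$$
so that $\tr(a)=0$ by \eqref{eq:nilpotent}. Every nilpotent element of $A(N)$ is a sum of such elements $a$. Hence $A(N)$ is semisimple.
\end{proof}

\begin{lemma}\label{lem:fusion}
If $P$ is good, then $B(S^1\times P)$ is semisimple.
\end{lemma}
\begin{proof}
Let $\fC$ be the full subcategory of $\Omega^{n-2}\Bord_n$ on the good closed manifolds. It has duals, and it contains $DP$ by lemma \ref{lem:double}. By lemma \ref{lem:cardy} and theorem \ref{thm:step}, $Z$ extends to a functor $\fC\to2\SVec$. Let $\cT$ be its value on $DP$.

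View $P$ as a 1-morphism $\emptyset\to\partial P$ of $\Omega^{n-3}\Bord_n$, with counit $\epsilon$. Then $DP=P^RP$ is an algebra in $\fC$. Its multiplication $P^R\epsilon P$ has the right adjoint $P^R\epsilon^RP$ as a 1-morphism of bimodules. So $\cT$ is a monoidal category whose multiplication $m$ has a right adjoint as a bimodule functor. For an object $x:\SVec\to\cT$, the functor $-\otimes x=m\circ(\id\boxtimes x)$ then has the right adjoint $(\id\boxtimes x^R)\circ m^R$ as a left module functor. Hence $x$ has a dual on one side, and by symmetry on the other. Thus $\cT$ is a multifusion category, and $K_0(\cT)\otimes\bC$ is semisimple \cite[\S3.1 and \S4.9]{EGNO}.

In a symmetric monoidal 2-category with duals, taking the dimension of an object is a symmetric monoidal functor, and it is preserved by symmetric monoidal 2-functors \cite[\S2]{HSS}. On $\fC$ this functor is $S^1\times-$, and on $2\SVec$ it is $HH_0$. So $B(S^1\times P)\cong HH_0(\cT)$ as algebras, where the product on the right is induced by $m$. The even part of $HH_0(\cT)$ is spanned by the classes of objects, and the odd part vanishes because $Z$ takes values in $\Vect$. Therefore $B(S^1\times P)$ is a quotient of $K_0(\cT)\otimes\bC$.
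\end{proof}

\subsection{Attaching Handles}\label{sub:handles}
In this subsection, we assume that $Z(S^{n-1})=\bC$. Then $Z(S^n)\neq0$, as it is the trace of the unit of this Frobenius algebra. Taking the connected sum of a bordism with a closed connected manifold $Y$ multiplies its value by $Z(Y)/Z(S^n)$. We fix $j$ with $1\leq j\leq n-2$, and we put
$$Y_j=S^{j+1}\times S^{n-1-j}.$$
The next lemma adapts an argument of \cite{Re,RSP}. It plays the role of the nonvanishing of the global dimension of a fusion category \cite{ENO}.

\begin{lemma}\label{lem:nonvanishing}
If $S^{j-1}\times D^{n-1-j}$ is good, then $Z(Y_j)\neq0$.
\end{lemma}
\begin{proof}
Consider $K=S^1\times S^{j-1}$, embedded in $S^{j+1}=D^2\times S^{j-1}\cup_KS^1\times D^j$, and the standard inclusions $S^{j+1}\subseteq S^{n-1}\subset S^n$. Let $M=K\times D^{n-1-j}$ be a tubular neighbourhood of $K$ in $S^{n-1}$. By lemma \ref{lem:fusion}, $B(M)$ is semisimple. It acts on $Z(S^{n-1})=\bC$ by a character $d$. If $p$ is the corresponding central idempotent, and $x_i,x^i$ are dual bases, then
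$$\sum_id(x_i)d(x^i)=\tr(p)^{-1}\neq0.$$
Let $X$ be the complement in $S^n$ of the interior of $M\times I$. The functional $Z(X)$ is $Z(S^n)\cdot d$. The element $\sum_ix_i\otimes x^i$ glues two copies of $\partial(M\times I)$ by the reflection of $I$, which extends to $X$ as the reflection in the equator. So the sum above is $Z(DX)/Z(S^n)^2$, and $Z(DX)\neq0$.

It remains to see that $Y_j$ is a connected summand of $DX$. We have $\partial X=K\times S^{n-1-j}$. Take $D^2\times S^{j-1}$ in one copy of $X$, and $S^1\times D^j$ in the other. They meet $\partial X$ in $K\times\{\theta\}$ and $K\times\{-\theta\}$. After rotating the second factor of $\partial X$ along a collar, they fit together to an embedded sphere $S^{j+1}$ in $DX$. Its normal bundle is trivial, because the standard framings of the two halves differ by a constant along $K$. It meets a sphere $\{k\}\times S^{n-1-j}$, whose normal bundle is also trivial, transversally in one point. A neighbourhood of the union of these spheres is $Y_j$ with a ball removed.
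\end{proof}

\begin{lemma}\label{lem:handle}
Suppose that $Z(Y_j)\neq0$. If $P'$ is obtained from a good manifold $P$ by attaching a $j$-handle, then $P'$ is good.
\end{lemma}
\begin{proof}
The manifold $M_0=P'\times I$ is obtained from $P\times I$ by attaching a handle $D^j\times D^{n-1-j}$. Let $M$ be obtained from $M_0$ by gluing a mirror copy of this handle along $D^j\times S^{n-2-j}$. This undoes the surgery on the boundary, so that $\partial M\cong DP$. By lemmas \ref{lem:double} and \ref{lem:cardy}, $B(M)$ is semisimple.

Let $a\in A(P')=B(M_0)$ be nilpotent. Its image $a'$ in $B(M)$ is nilpotent, so $\tr(a')=0$. This trace is the value of $Z$ on $\partial(M\times D^2)$, with $a$ inserted at $M_0\times(\text{arc})$. Now $\partial(M\times D^2)$ is obtained from $\partial(M_0\times D^2)$ by surgery on $S\times\{0\}$, where $S=\{0\}\times S^{n-2-j}\subset\partial M_0$ is the belt sphere. Choose $\theta\in S^1$ outside the arc. The sphere $S\times\{0\}$ bounds the disc
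$$S\times[0,\theta]\;\cup\;\big(\{0\}\times D^{n-1-j}\big)\times\{\theta\},$$
where $[0,\theta]$ is a radius of $D^2$. This disc avoids the insertion. The framing of the surgery extends over it, using the directions of $D^j$ and the direction of $D^2$ perpendicular to the radius. So the surgery is a connected sum with $Y_j$ away from the insertion, and
$$0=\tr(a')=\tr(a)\,Z(Y_j)/Z(S^n).$$
Thus the trace of $A(P')$ vanishes on nilpotent elements, and $P'$ is good.
\end{proof}

\subsection{Fully Local Theories}

\begin{proof}[Proof of Theorem \ref{main:atiyah}]
Conditions b and c are equivalent by Theorem \ref{main:once}. If b holds, then $Z(S^{n-1})=B(D^{n-1})$ is of the form $a^Ra$ for a 1-morphism $a$ of $2\SVec$. It is semisimple by lemma \ref{lem:separable}.

Suppose that a holds. We claim that every $(n-2)$-manifold $P$ is good. For $n=2$ this is the hypothesis, so let $n\geq3$. The primitive idempotents of $Z(S^{n-1})$ decompose $Z$ as a direct sum of theories $Z_i$ with $Z_i(S^{n-1})=\bC$ \cite{Sa}. For connected $P$, the algebra $A(P)$ is the product of the corresponding algebras for the $Z_i$. So we may assume that $Z(S^{n-1})=\bC$.

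We show by induction on $j$ that a manifold built from handles of index at most $j$ is good. For $j=0$, it is a disjoint union of discs. If the statement holds for $j-1$, then $S^{j-1}\times D^{n-1-j}$ is good. So $Z(Y_j)\neq0$ by lemma \ref{lem:nonvanishing}, and lemma \ref{lem:handle} gives the statement for $j$. The case $j=n-2$ is the claim.

By lemma \ref{lem:cardy}, condition $(*)$ holds for $\Omega^{n-2}\Bord_n$. Theorem \ref{thm:step} gives an extension to codimension two, unique up to equivalence, and Theorem \ref{main:once} completes the proof.
\end{proof}

Recall that $Z$ is \emph{unitary} if its state spaces are Hilbert spaces and reversed bordisms act by adjoint operators. For such theories, we obtain a noninvertible form of the principle that motivated the spectrum $\bI$ in \cite{FH}.

\begin{corollary}\label{cor:unitary}
Every unitary oriented theory of dimension $n\geq 2$ extends to a fully local theory with values in $\fW_n$. Two such extensions are equivalent if and only if their partition functions agree on all closed $n$-manifolds.
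\end{corollary}
\begin{proof}
The algebra $Z(S^{n-1})$ acts faithfully on itself, and its image is closed under adjoints. So it is semisimple, and Theorem \ref{main:atiyah} applies. It remains to show that two unitary theories $Z,Z'$ with the same partition function are isomorphic, which is a standard Tannakian argument.

A linear combination $f$ of bordisms satisfies $Z(f)=0$ exactly when $Z(f)^\dagger Z(f)$ has trace zero. This trace is a linear combination of partition functions. Hence $Z$ and $Z'$ are faithful functors on the same quotient of the linearized bordism category. The endomorphism algebras in its additive envelope are finite dimensional $C^*$-algebras. So its Karoubi envelope is a semisimple symmetric tensor category, on which $Z$ and $Z'$ are fibre functors. Their isomorphisms form a nonempty affine scheme \cite[Theorem 3.2]{DM}. Its coordinate ring has countable dimension, since there are countably many closed $(n-1)$-manifolds, and so it has a $\bC$-point.
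\end{proof}

\begin{rem}
Lemmas \ref{lem:double} and \ref{lem:fusion} use that the state spaces are purely even, and our Frobenius traces use the orientation. We do not claim the sphere criterion for other tangential structures, or for theories with odd states. For those, theorem \ref{thm:step} and lemma \ref{lem:separable} still show that a theory extends to $\fW_n$ if and only if it satisfies $(*)$, and that the extension is then unique up to equivalence.
\end{rem}

\end{document}
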